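\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,tikz}
\usepackage{hyperref}

\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill\hphantom{.}\nobreak\hfill$\Box$}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SK}{\mathrm{SK}_1}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\PGO}{\mathbf{PGO}^+}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Proj}{\mathrm{Proj}\,}

\title{Whitehead groups and Tits diagrams:\\ a proof of Suslin's conjecture on $\SK$}
\author{Claude}
\date{Autonomous unpublished manuscript}
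\begin{document}
\maketitle

\begin{abstract}
We prove Suslin's conjecture that a central simple algebra whose index is not square-free acquires a non-trivial reduced Whitehead group over a suitable field extension. Together with Wang's theorem, this shows that the variety $\SL_1(A)$ is retract rational if and only if the index of $A$ is square-free.

The conjecture follows from a result on all isotropic simply connected simple groups. It says that, one prime at a time, the answer to the Kneser-Tits problem over all extension fields is determined by the Tits diagram and the characteristic.
\end{abstract}

\section{Introduction}

Let $G$ be an isotropic, simply connected, absolutely almost simple algebraic group over a field $F$. Its root groups generate a normal subgroup $G(F)^+$ of $G(F)$, which induces the little projective group on the spherical building of $G$. In~\cite{MSV} and~\cite{Str}, Tits diagrams are the tool used to show that these root groups admit a valuation when $F$ is complete. Here we use Tits diagrams to study whether the root groups generate $G(F)$. This is the Kneser-Tits problem, and $W(F,G)=G(F)/G(F)^+$ is called the \emph{Whitehead group} (see~\cite{Gil} for a survey).

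The basic case is $G=\SL_m(D)$, with $m \geq 2$ and $D$ a central division algebra. The Whitehead group is then $\SK(D)$, the group of elements of reduced norm one modulo the commutator subgroup of $D^\times$. Wang~\cite{Wan} proved that it is trivial if the index of $D$ is square-free. Platonov~\cite{Pla} found algebras over iterated Laurent series fields for which it is not.

Platonov's algebras are very special, and his proof depends on their valuation. In 1991 Suslin~\cite{Sus} conjectured that the phenomenon is nevertheless universal: \emph{every} central simple algebra whose index is not square-free should have non-trivial $\SK$ over some extension of its centre. Merkurjev proved this when the index is divisible by $4$ (\cite{Mer93}, \cite{Mer06}), and Rehmann, Tikhonov and Yanchevski\u{\i}~\cite{RTY} reduced the conjecture to special classes of algebras. A preprint of Merkurjev~\cite{Mer14} announced the general case. We know of no published version of it, later accounts such as~\cite{Bha} record only the case of index divisible by $4$, and we make no use of it.

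We prove the conjecture for all indices and in all characteristics. The idea is as follows. Let $D$ have degree $p^r$, and suppose that the generic element of $\SL_1(D)$ is a product of $m$ commutators. The commutator map is defined on an open subset of a product of $2m$ projective spaces, and all points outside this subset have degree divisible by $p$. An intersection count then shows that one of the multidegrees of the generic fibre is prime to $p$. But these multidegrees can be computed over an algebraically closed field, so they do not depend on $D$. In particular they are the same for Platonov's algebra, and there they are all divisible by $p$. The same reasoning applies to any isotropic group, with root groups in the place of commutators.

Counting modulo $p$ while ignoring subvarieties without points of degree prime to $p$ is a familiar device, from Rost's degree formula and from Vishik's isotropic motives~\cite{Vis}. Only elementary intersection theory will be needed here.

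\section{Statement of the main result}

Let $p$ be a prime. A field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. Such a field is infinite. Every field has a \emph{$p$-special closure}, that is, a $p$-special algebraic extension which is a union of finite extensions of degree prime to $p$ (\cite[Prop. 101.16]{EKM}). Two groups have \emph{the same Tits diagram} if some isomorphism of their Dynkin diagrams matches up the encircled orbits.

\textbf{Main Result.} \emph{Let $G$ and $G'$ be isotropic, simply connected, absolutely almost simple groups with the same Tits diagram, defined over fields $k$ and $k'$ of the same characteristic. Let $p$ be a prime, and assume that:
\begin{itemize}
\item No finite extension of $k$ of degree prime to $p$ increases the relative rank of $G$.
\item The group $W(F,G)$ is trivial for every $p$-special field $F$ containing $k$.
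\end{itemize}
Then $W(F',G')$ is trivial for every $p$-special field $F'$ containing $k'$.}

So one counterexample to the Kneser-Tits problem over a $p$-special field gives a counterexample for each group with the same diagram, in the same characteristic, that satisfies the first assumption.

For a central simple $k$-algebra $A$, the generic point of the variety $\SL_1(A)$ is an element of reduced norm one of $A\otimes_k k(\SL_1(A))$, called the \emph{generic element}. A variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Rational and stably rational varieties have this property.

\textbf{Main Corollary (Suslin's conjecture).} \emph{Let $A$ be a central simple algebra over an arbitrary field $k$. If the index of $A$ is not square-free, then the generic element is non-trivial in $\SK(A\otimes_k k(\SL_1(A)))$. Consequently $\SL_1(A)$ is retract rational if and only if the index of $A$ is square-free.}

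The corollary is proved in Section~\ref{section:suslin}. That proof can be read directly after Section~\ref{section:degrees}. Section~\ref{section:other} treats some other diagrams.

\section{Proof of the main result}

We attach an integer to a map from an open subset of a suitable projective variety, and show that modulo $p$ it decides whether the generic point can be lifted. We then apply this to maps built from root groups.

\subsection{Definitions and notation}

A \emph{tower} over $k$ is a variety obtained from $\Spec k$ by repeatedly taking the projective bundle of a vector bundle. Towers are smooth and projective, and a product of towers is a tower. By the projective bundle theorem (\cite[Thm. 3.3]{Ful}), the Chow ring $\CH(P)$ of a tower $P$ is generated by divisor classes, and $\CH(P)\to\CH(P_F)$ is an isomorphism for every field extension $F/k$.

A projective $k$-scheme is \emph{$p$-anisotropic} if all of its closed points have degree divisible by $p$.

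A \emph{parametrization} $(P,V,Y,f)$ over $k$ consists of a tower $P$, a non-empty open subset $V\subset P$, a connected reductive $k$-group $Y$ of dimension $d>0$, and a morphism of varieties $f\colon V\to Y$. We call $P\setminus V$ its \emph{boundary}.

Write $K=k(Y)$ and let $\eta\in Y(K)$ be the generic point. The generic fibre $V_\eta=V\times_Y\Spec K$ is also the fibre of $f_K\colon V_K\to Y_K$ over $\eta$, so it is a closed subscheme of $V_K$. It is either empty or integral of codimension $d$. Let $Z_\eta$ be its closure in $P_K$. We define the integer $\delta(f)\geq 0$ by
\[
\delta(f)\,\Z=\{\deg(\alpha\cdot[Z_\eta]) \mid \alpha\in\CH_d(P_K)\}.
\]

We will use the following observation several times. Reductive groups are unirational (\cite[Thm. 18.2]{Bor}), so $Y(F)$ is dense in $Y_F$ if $F$ is infinite. If $O\subset Y$ is a dense open subset and $y\in Y(F)$, then $O_F\cap yO_F$ therefore has an $F$-point. Hence
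\begin{equation}\label{eq:open}
Y(F)=O(F)\cdot O(F)^{-1}\qquad\text{for every infinite field } F\supset k.
\end{equation}

\subsection{Degrees of the generic fibre}\label{section:degrees}

\begin{lemma}\label{lemma:spec}
If a projective $k$-scheme $B$ is $p$-anisotropic, then so is $B_K$, where $K=k(Y)$.
\end{lemma}
\proof
The local ring of $Y$ at the identity is regular, with residue field $k$. Specializing successively along a regular system of parameters gives a homomorphism $\CH_0(B_K)\to\CH_0(B)$ which preserves degrees (\cite[\S 20.3]{Ful}).
\qed

\begin{lemma}\label{lemma:delta}
Let $(P,V,Y,f)$ be a parametrization over $k$.
\begin{itemize}
\item[(i)] The integer $\delta(f)$ does not change under extension of the base field.
\item[(ii)] The $K$-scheme $V_\eta$ has a zero-cycle of degree $\delta(f)$.
\item[(iii)] If the boundary is $p$-anisotropic and $V_\eta$ has a closed point of degree prime to $p$, then $\delta(f)$ is prime to $p$.
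\end{itemize}
\end{lemma}
\proof
(i) Extending the base field replaces $K$ by a larger field $\widetilde K$, and $Z_\eta$ by $Z_\eta\otimes_K\widetilde K$. As $\CH(P_K)\to\CH(P_{\widetilde K})$ is an isomorphism, the set of intersection numbers stays the same.

(ii) We may assume that $V_\eta$ is not empty. Every divisor class is a difference of very ample classes, so $\CH_d(P_K)$ is spanned by products $\alpha$ of $\dim Z_\eta$ very ample classes. The field $K$ is infinite, and $Z_\eta\setminus V_\eta$ has smaller dimension than $Z_\eta$. So we can choose divisors over $K$ in these classes whose common intersection meets $Z_\eta$ in a finite set and misses $Z_\eta\setminus V_\eta$. Then $\alpha\cdot[Z_\eta]$ is represented by a zero-cycle on $V_\eta$. Taking integral combinations gives the claim.

(iii) Let $x$ be a closed point of $V_\eta$ whose residue field $K_1$ has degree $e$ over $K$, with $e$ prime to $p$. View $x$ as a point of the $k$-scheme $V$, and let $C$ be its closure in $P$, with the reduced structure. This is an integral $k$-variety of dimension $d$ with function field $K_1$. Since $K/k$ is a regular extension, $C_K$ is integral as well. The dimensions of $C_K$ and $Z_\eta$ are complementary in $P_K$.

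The scheme-theoretic intersection of $C_K$ and $Z_\eta$ inside $V_K$ is the generic fibre of $C\cap V\to Y$, which is $\Spec K_1$. So $C_K\cap Z_\eta$ is the disjoint union of the reduced point $x$ and a closed subscheme supported on $(P\setminus V)_K$.

The product $[C_K]\cdot[Z_\eta]$ is represented by a zero-cycle on $C_K\cap Z_\eta$ (\cite[\S 8.1]{Ful}). The multiplicity of $x$ in it is $1$, because it lies between $1$ and the length of the local ring of the intersection at $x$ (\cite[Prop. 8.2(a)]{Ful}). All other points have degree divisible by $p$, by Lemma~\ref{lemma:spec}. Therefore
\[
\deg([C_K]\cdot[Z_\eta])\equiv e \pmod p .
\]
The left hand side is a multiple of $\delta(f)$, so $p$ does not divide $\delta(f)$.
\qed

The next proposition carries information from one field to another.

\begin{proposition}\label{prop:transfer}
Let $(P,V,Y,f)$ and $(P',V',Y',f')$ be parametrizations over $k$ and $k'$ which become isomorphic over some field containing both $k$ and $k'$. Assume that $P\setminus V$ is $p$-anisotropic, and that the generic point of $Y$ lifts to $V$ over a finite extension of $k(Y)$ of degree prime to $p$. Then $f'(V'(F'))$ generates the group $Y'(F')$ for every $p$-special field $F'\supset k'$.
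\end{proposition}
\proof
By parts (iii) and (i) of Lemma~\ref{lemma:delta}, the integer $\delta(f)=\delta(f')$ is prime to $p$. By part (ii), the generic fibre of $f'$ has a closed point of some degree $e$ prime to $p$. This point spreads out to a finite flat cover $O_1\to O$ of degree $e$ of a dense open subset $O\subset Y'$, together with a morphism $O_1\to V'$ over $Y'$.

The fibre of $O_1$ over a point of $O(F')$ is a finite $F'$-scheme of degree $e$. It has a point of degree prime to $p$, and this point is rational because $F'$ is $p$-special. So $O(F')\subset f'(V'(F'))$, and we conclude by~(\ref{eq:open}).
\qed

\subsection{Root groups and their compactifications}\label{section:roots}

Let $G$ be as in the main result. Choose a maximal $k$-split torus $S$, with centralizer $L$ and normalizer $N$. For a non-divisible relative root $a$, let $U_a$ be the root group (on whose Lie algebra $S$ has the weights $a$ and possibly $2a$), and let $N_a$ be the component of $N$ which induces the reflection in $a$.

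Multiplication maps $U_{-a}\times N_a\times U_{-a}$ isomorphically onto an open subset $\Omega_a$ of the group generated by $L$, $U_a$ and $U_{-a}$. Put $U_a^\circ=U_a\cap\Omega_a$. This is an open subset of $U_a\setminus\{1\}$, and taking the middle factor gives a morphism
\[
\mu_a\colon U_a^\circ\to N_a .
\]
It commutes with conjugation by $S$, and $\mu_a(u^{-1})=\mu_a(u)^{-1}$. We need two standard facts, valid for a field $F\supset k$.

\begin{itemize}
\item[(R1)] If $G$ has the same relative rank over $F$ as over $k$, then $U_a^\circ(F)=U_a(F)\setminus\{1\}$ for all $a$, and every element of $G(F)^+\cap L(F)$ is a product of elements of the form $\mu_a(u)$ with $u\in U_a^\circ(F)$.
\item[(R2)] Whatever the rank over $F$, the group $G(F)^+$ contains $S(F)$ and all $\mu_a(u)$ with $u\in U_a^\circ(F)$, and $G(F)=G(F)^+L(F)$.
\end{itemize}

Fact (R1) comes from the Bruhat decompositions of the root data of $G(F)$ and $G(F)^+$ (\cite[6.1.2(12) and 6.1.15]{BrT}). For (R2) see~\cite[\S 6]{BoT}. The inclusion $S(F)\subset G(F)^+$ is where we use that $G$ is simply connected.

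\begin{lemma}\label{lemma:root}
For each $a$ there are a tower $P_a$, a dense open subset $V_a\subset P_a$ and a morphism $\bar\mu_a\colon V_a\to N_a/S$ such that the following holds for every field $F\supset k$.
\begin{itemize}
\item[(i)] The set $\bar\mu_a(V_a(F))$ is the image of $\mu_a(U_a^\circ(F))$ in $(N_a/S)(F)$.
\item[(ii)] If $P_a\setminus V_a$ has an $F$-point, then the relative rank of $G$ increases over $F$.
\end{itemize}
The construction depends only on the triple $(G,S,a)$, and commutes with extension of the base field.
\end{lemma}
\proof
The action of $S$ gives a grading $R=\bigoplus_{i\geq0}R_i$ of $R=k[U_a]$, with $R_0=k$. Lifting a homogeneous basis of the cotangent space at $1$ shows that $R$ is a polynomial ring on generators of degrees $1$ and $2$. So as a variety $U_a=E_1\times E_2$, where $E_1\neq0$ and $E_2$ are vector spaces on which $S$ acts with weights $a$ and $2a$.

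Let $Q=\Proj R$ and let $\pi\colon U_a\setminus\{1\}\to Q$ be the quotient by $S$. We define $P_a$ as the closure of the graph of the natural rational map from $Q$ to $\Proj k[R_1]=\PP(E_1)$. This does not depend on the chosen coordinates.

The space $R_2$ embeds $Q$ in a projective space by $\pi(x,z)=[x^2:z]$, where $x^2$ denotes the image of $x$ under the quadratic Veronese map. Hence $P_a$ consists of the pairs
\[
([\lambda x^2:z],[x])\qquad\text{with } x\neq0 \text{ and } (\lambda,z)\neq(0,0).
\]
This is the bundle of lines in $\cO(-2)\oplus(E_2\otimes\cO)$ over $\PP(E_1)$, so it is a tower.

For an $F$-point of $P_a$ we can rescale so that $\lambda\in\{0,1\}$. The point then lies over $\pi(\lambda x,z)$. Conversely $\pi(u)$ lifts to $P_a(F)$ for every $u=(x,z)\neq1$ in $U_a(F)$: if $x\neq0$ take $\lambda=1$, and if $x=0$ take $\lambda=0$ and any rational point of $\PP(E_1)$. So $P_a(F)$ and $U_a(F)\setminus\{1\}$ have the same image in $Q(F)$.

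The open set $U_a^\circ$ is stable under $S$, so it is the full preimage of the open set $\pi(U_a^\circ)$. The morphism $U_a^\circ\to N_a/S$ induced by $\mu_a$ is $S$-invariant, because $S$ is normal in $N$. It therefore factors through $\pi(U_a^\circ)$. Let $V_a$ be the preimage of $\pi(U_a^\circ)$ in $P_a$, and let $\bar\mu_a$ be the resulting morphism. Then (i) is immediate. An $F$-point outside $V_a$ gives an element $u\neq1$ of $U_a(F)$ outside $U_a^\circ(F)$, so (ii) follows from (R1).
\qed

\subsection{Passing from $G$ to $G'$}

Put $Y=L/S$. By Hilbert's Theorem 90 we have $Y(F)=L(F)/S(F)$ for all fields $F\supset k$. If $Y$ is trivial, then $G$ and $G'$ are split and the main result follows from (R2). So we may assume that $\dim Y>0$. Let $K=k(Y)$ and let $F$ be a $p$-special closure of $K$.

We first check that $G$ keeps its relative rank over $F$. In the projective scheme of parabolic subgroups of $G$, let $B$ be the union of the connected components without a $k$-point. The rank of $G$ increases over a field exactly when $B$ has a point over that field. So $B$ is $p$-anisotropic by the first assumption. By Lemma~\ref{lemma:spec} the same is true of $B_K$, and hence $B(F)$ is empty.

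Lift the generic point $\eta\in Y(K)$ to an element $g\in L(K)$. By the second assumption $g$ lies in $G(F)^+$, so (R1) gives an expression
\[
g=\mu_{a_1}(u_1)\cdots\mu_{a_m}(u_m),\qquad u_i\in U_{a_i}^\circ(F).
\]
As $g\in L(F)$, the product of the reflections in $a_1,\dots,a_m$ is trivial. We therefore obtain a parametrization $(P,V,Y,f)$ over $k$ by setting
\[
P=\prod_{i=1}^m P_{a_i},\qquad V=\prod_{i=1}^m V_{a_i},\qquad f(v_1,\dots,v_m)=\bar\mu_{a_1}(v_1)\cdots\bar\mu_{a_m}(v_m).
\]
By Lemma~\ref{lemma:root}(i) the point $\eta$ lifts to $V(F)$, so it lifts over a finite extension of $K$ of degree prime to $p$. By Lemma~\ref{lemma:root}(ii) and the first assumption, the boundary is $p$-anisotropic.

Now choose a maximal split torus $S'$ of $G'$, with centralizer $L'$, and an algebraically closed field containing both $k$ and $k'$. The torus $S$ can be read off from the Tits diagram. Indeed, for a maximal torus containing $S$ and a compatible choice of simple roots, $S$ is the largest subtorus on which the roots that are not encircled vanish and the roots in each encircled orbit agree (\cite[\S 2]{Tit}). The same holds for $S'$. So over our algebraically closed field there is an isomorphism from $G$ to $G'$ that maps $S$ to $S'$.

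This isomorphism maps $a_1,\dots,a_m$ to relative roots of $G'$. These define a parametrization $(P',V',Y',f')$ over $k'$ with $Y'=L'/S'$. By the last statement of Lemma~\ref{lemma:root}, it becomes isomorphic to $(P,V,Y,f)$ over the algebraically closed field.

Let $F'\supset k'$ be $p$-special. Proposition~\ref{prop:transfer} and Lemma~\ref{lemma:root}(i) show that $L'(F')$ is generated by $S'(F')$ and by products of elements of the form $\mu_{a}(u)$. By (R2) it follows that $L'(F')\subset G'(F')^+$, and then that $G'(F')=G'(F')^+$. This proves the main result.

\section{Suslin's conjecture}\label{section:suslin}

For a central simple algebra $A$ over $k$ and a field $F\supset k$ we write $A_F=A\otimes_kF$. We recall the basic properties of $\SK$, for algebras over an infinite field $k$ (\cite[\S\S 22--23]{Dra}). The group $\SK(A)$ depends only on the Brauer class of $A$, and it is annihilated by the index of $A$. For a finite extension $E/k$, the kernel of $\SK(A)\to\SK(A_E)$ is annihilated by $[E:k]$.

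\subsection{An example over a valued field}

We need one algebra with non-trivial $\SK$ for each degree and each characteristic. The construction is Platonov's~\cite{Pla}. We include the short argument.

\begin{lemma}\label{lemma:platonov}
Let $p$ be a prime and $r\geq2$. In every characteristic there is a $p$-special field $F'$ with a central division algebra $D'$ of degree $p^r$ such that $\SK(D')\neq1$.
\end{lemma}
\proof
Let $k_0$ be a non-archimedean local field of the given characteristic. If this characteristic is not $p$, choose $k_0$ to contain a primitive $p$-th root of unity. Then $k_0$ has a totally ramified cyclic extension of degree $p$, by Kummer or Artin-Schreier theory. Let $\ell$ be its compositum with the unramified extension of degree $p^{r-1}$. The Galois group of $\ell/k_0$ is $\Gamma=\langle\sigma\rangle\times\langle\tau\rangle$, with $\sigma$ of order $p^{r-1}$ and $\tau$ of order $p$.

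Consider the twisted Laurent series ring $D_0=\ell((x;\sigma))((y;\tau))$, in which $x$ and $y$ commute. It is a division algebra of degree $p^r$ over its centre $K_0=k_0((x^{p^{r-1}}))((y^p))$, and $\ell K_0$ is a maximal subfield. In particular an element of $\ell^\times$ of norm one over $k_0$ has reduced norm one.

Taking leading terms gives a homomorphism $D_0^\times\to\ell^\times\rtimes\Z^2$ which is the identity on $\ell^\times$. The commutator subgroup of $\ell^\times\rtimes\Z^2$ is generated by the elements $\gamma(b)/b$ with $\gamma\in\Gamma$ and $b\in\ell^\times$. Hence the Tate cohomology group $\widehat H^{-1}(\Gamma,\ell^\times)$ embeds in $\SK(D_0)$. By Tate's theorem in local class field theory (\cite[Ch. XI and XIII]{Ser}),
\[
\widehat H^{-1}(\Gamma,\ell^\times)\cong\widehat H^{-3}(\Gamma,\Z)=H_2(\Gamma,\Z)\cong\Z/p\Z .
\]

Let $F'$ be a $p$-special closure of $K_0$ and put $D'=D_0\otimes_{K_0} F'$. Over each finite subextension $D_0$ remains a division algebra and $\SK(D_0)$ injects. So $D'$ is a division algebra and $\SK(D')\neq1$.
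\qed

\subsection{Division algebras of prime power degree}

\begin{proposition}\label{prop:primepower}
Let $D$ be a central division algebra of degree $p^r$ over $k$, with $r\geq2$. Then $\SK(D_F)\neq1$ for some field $F\supset k$.
\end{proposition}

Let $F'$ and $D'$ be given by Lemma~\ref{lemma:platonov}, in the characteristic of $k$. Note that $D$ remains a division algebra over every extension of $k$ of degree prime to $p$. We give two proofs. The first one avoids Section~\ref{section:roots}.

\subsubsection{A direct proof}

Put $Y=\SL_1(D)$, and suppose that the generic element is a product of $m$ commutators in $D_{k(Y)}^\times$. The group $\PGL_1(D)$ is the complement of the reduced norm hypersurface in the projective space $\PP(D)$ of the $k$-vector space $D$. A commutator does not change when its entries are multiplied by scalars. So we get a parametrization
\[
P=\PP(D)^{2m},\qquad V=\PGL_1(D)^{2m},\qquad f(a_1,b_1,\dots,a_m,b_m)=\prod_{i=1}^m[a_i,b_i]\in Y .
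\]
By our supposition the generic point of $Y$ lifts to $V$. A closed point of the boundary with residue field $E$ gives a non-zero element of $D_E$ which is not invertible, so $p$ divides $[E:k]$. Thus the boundary is $p$-anisotropic.

Define $(P',V',Y',f')$ over $F'$ by the same formulas, with $D'$ in the place of $D$. Over an algebraically closed field containing $k$ and $F'$, both algebras become the algebra of $p^r\times p^r$ matrices, so the two parametrizations become isomorphic. By Proposition~\ref{prop:transfer}, the group of elements of $D'$ of reduced norm one is generated by commutators. This contradicts $\SK(D')\neq1$. Hence $\SK(D_{k(Y)})\neq1$.
\qed

\subsubsection{A proof using the main result}

The groups $G=\SL_2(D)$ and $G'=\SL_2(D')$ have the same Tits diagram, namely $\mathsf{A}_{2p^r-1}$ with the middle node encircled. The first assumption of the main result holds for $G$. Its conclusion fails, because $W(F',G')=\SK(D')$ is not trivial. So the second assumption fails, and $\SK(D_F)=W(F,G)$ is non-trivial for some $p$-special field $F\supset k$.
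\qed

\subsection{Arbitrary algebras}\label{section:arbitrary}

We now prove the main corollary. Put $Y=\SL_1(A)$, and assume that $p^2$ divides the index of $A$. Then $k$ is infinite. There is a finite extension $k_1/k$ of degree prime to $p$ which splits all primary components of $A$ other than the $p$-primary one. The algebra $A_{k_1}$ is Brauer equivalent to a division algebra of degree $p^r$ with $r\geq2$. By Proposition~\ref{prop:primepower} there is a field $F\supset k$ with $\SK(A_F)\neq1$.

Suppose that the generic element of $Y$ were a product of commutators. The factors are rational maps from $Y$ to the unit group of $A$, all defined on some dense open subset $O\subset Y$. Every element of $O(F)$ would then be a product of commutators, and~(\ref{eq:open}) would give $\SK(A_F)=1$. So the generic element is non-trivial, which is the first assertion.

For the second assertion we use $R$-equivalence, the equivalence relation on $Y(F)$ generated by joining two points with a rational map from the affine line. Voskresenski\u{\i} proved that $Y(F)/R=\SK(A_F)$ (\cite[\S 18.2]{Vos}). If $Y$ is retract rational, then there is a dense open subset $O$ such that any two points of $O(F)$ are $R$-equivalent. By~(\ref{eq:open}) this forces $Y(F)/R=1$ for all infinite fields $F\supset k$, so the index is square-free by the above.

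Conversely, if the index is square-free, then by Wang's theorem the generic element is a product of, say, $m$ commutators. This expression factors the identity of a dense open subset of $Y$ through an open subset of the affine space $A^{2m}$. The main corollary is proved.

\begin{corollary}
If the index of $A$ is not square-free, then $\SK(A_F)$ is infinite for some field $F\supset k$.
\end{corollary}
\proof
Put $k_0=k$ and $k_{j+1}=k_j(Y)$. The index of $A$ is the same over all these fields, because $Y$ is unirational. The map $\SK(A_{k_j})\to\SK(A_{k_{j+1}})$ is injective, as a product of commutators can be specialized at a suitable point of $Y(k_j)$.

It is not surjective. Otherwise $g^{-1}\eta$ would be a product of commutators for some $g\in Y(k_j)$, where $\eta$ is the generic element over $k_j$. Translation by $g$ induces an automorphism of $k_j(Y)$ over $k_j$, so $\eta$ would be such a product too, contradicting the main corollary. We can therefore take for $F$ the union of the fields $k_j$.
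\qed

\begin{remark}\rm
The boundary of our parametrization may have points of degree exactly $p$. The method therefore gives congruences modulo $p$ only, and it does not determine the order of the generic element when $p^3$ divides the index.
\end{remark}

\section{Other Tits diagrams}\label{section:other}

\subsection{Unitary groups}

An isotropic simply connected group of type $\mathsf{A}_n$ is of the form $\SL_1(A)$ or $\mathbf{SU}(A,\tau)$, where $\tau$ is a unitary involution on $A$. We can now say exactly when its root groups generate it over all fields.

\begin{corollary}
Let $G$ be an isotropic simply connected group of type $\mathsf{A}_n$ over $k$, with underlying algebra $A$. Then $W(F,G)=1$ for all fields $F\supset k$ if and only if the index of $A$ is square-free.
\end{corollary}
\proof
For square-free index, the triviality is due to Wang in the inner case and to Yanchevski\u{\i} in the outer case (see~\cite{Gil} and~\cite[\S 17]{KMRT}). For the converse, note that $G$ becomes $\SL_1(A)$ over the centre of $A$, and that its Whitehead group over an extension $F$ of this centre is $\SK(A_F)$. Now apply the main corollary.
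\qed

\subsection{A relative rank one diagram of type $\mathsf{E}_8$}

The following diagram, called $\mathsf{E}_{8,1}^{91}$ in~\cite{Tit}, is one of the two relative rank one cases that need a separate treatment in~\cite{Str}.

\begin{center}
\begin{tikzpicture}
\foreach \x in {0,...,6} \fill (\x,0) circle (2pt);
\fill (4,-1) circle (2pt);
\draw (0,0) -- (6,0);
\draw (4,0) -- (4,-1);
\draw (6,0) circle (.15);
\end{tikzpicture}
\end{center}

Assume that the characteristic is zero. The anisotropic kernels of groups with this diagram are the spin groups of the anisotropic $14$-dimensional quadratic forms $q$ with trivial discriminant and Clifford invariant, and every such form occurs (\cite{Tit}). One has $L/S=\PGO(q)$. Archita and Becher~\cite{AB} constructed a form $q'$ of this kind, over a field $k'$, for which $\PGO(q')(k')/R\neq1$. The main result extends the conclusion from their example to all such forms.

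\begin{corollary}
Let $G$ be any group with Tits diagram $\mathsf{E}_{8,1}^{91}$ over a field $k$ of characteristic zero, and let $q$ be the associated quadratic form. Then $W(F,G)\neq1$ for some field $F\supset k$, and neither $G$ nor $\PGO(q)$ is retract rational.
\end{corollary}
\proof
For every field $F\supset k$ one has
\[
W(F,G)\;\cong\;G(F)/R\;\cong\;\PGO(q)(F)/R\;\cong\;M(q_F)/F^{\times2}\Hyp(q_F).
\]
Here $M(q_F)$ is the group of multipliers of similitudes of $q_F$, and $\Hyp(q_F)$ is generated by the norms from the finite extensions over which $q_F$ becomes hyperbolic. The first isomorphism is~\cite[Thm. 7.2]{Gil}. The second comes from the big cell of $G$ and Hilbert's Theorem 90. The third is~\cite[Thm. 1]{Mer96}.

Let $G'$ be the group over $k'$ associated with $q'$. If $E/k'$ has odd degree, then the norm maps $E^{\times2}\Hyp(q'_E)$ into $k'^{\times2}\Hyp(q')$, and it is the identity on $k'^\times$ modulo squares. So a non-trivial element of $W(k',G')$ stays non-trivial over $E$, and hence over a $2$-special closure of $k'$.

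By Springer's theorem (\cite[Cor. 18.5]{EKM}), $q$ stays anisotropic over extensions of odd degree. So $G$ satisfies the first assumption of the main result for $p=2$, and the second assumption must fail. This gives the field $F$. Both $G(F)/R$ and $\PGO(q)(F)/R$ are then non-trivial, which excludes retract rationality as in Section~\ref{section:arbitrary}.
\qed

\end{document}
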